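\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cC}{\mathcal C}
\newcommand{\sP}{\mathsf P}\newcommand{\sQ}{\mathsf Q}\newcommand{\sL}{\mathsf L}
\newcommand{\ee}{\mathbf e}\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\hol}{hol}

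\title{Langlands Duality for Skein Modules of Simply Laced Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every closed oriented 3-manifold, the skein modules attached
to a simply laced semisimple group and to its Langlands dual have the same
dimension at generic $q$. This establishes the conjecture of Ben-Zvi,
Gunningham, Jordan and Safronov in types $A$, $D$ and $E$, in particular for
$SL_n$ and $PGL_n$ for all $n$. More precisely, we show that the dimensions of
the sectors of given electric charge and magnetic flux are invariant under
$SL_2(\Z)$. The main step splits the skein module, at roots of unity of large
order, according to a Chern--Simons invariant which is defined also at the
points at infinity of the character variety.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $M$ is a closed connected oriented 3-manifold and $G$ is a simply
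connected, simply laced, complex semisimple group. We write $H$ for a maximal
torus, $\sP\supset\sQ$ for the weight and root lattices, and $(\,,)$ for the
form in which roots have square length $2$. This form identifies $Z=\sP/\sQ$
with the center of $G$ and with its own dual. Put $\ee(t)=e^{2\pi it}$. We work
over an algebraic closure $\Bbbk$ of $\C(v)$, with $q=v^{2|Z|}$.

\subsection{Summary of results}
For a subgroup $\Gamma\subset Z$, the \emph{skein module} $\Sk_{G/\Gamma}(M)$ is
the span of the ribbon graphs in $M$ colored by $\Rep_q(G/\Gamma)$, modulo the
relations which hold in a ball. It quantizes the ring of functions on the
character variety of $M$, and it is finite dimensional~\cite{GJS}. The Langlands
dual of $G/\Gamma$ is $G/\Gamma^\perp$.

\begin{theorem}\label{main}
For every $M$, $G$ and $\Gamma$ we have
\[
\dim\Sk_{G/\Gamma}(M)=\dim\Sk_{G/\Gamma^\perp}(M).
\]
In particular $\dim\Sk_{SL_n}(M)=\dim\Sk_{PGL_n}(M)$ for all $n$.
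\end{theorem}

This is the conjecture of Ben-Zvi, Gunningham, Jordan and
Safronov~\cite[Conjecture 1.1]{J} for all simply laced groups.

\begin{remark}
Factors of type $F_4$ and $G_2$ split off and are self-dual, so the conjecture
follows for every semisimple group with no factor of type $B_n$ or $C_n$,
$n\geq2$. We prove nothing about those two types.
\end{remark}

\subsubsection{Electric-magnetic duality}
For each \emph{flux} $b\in H_1(M;Z)$ there is a twisted skein module
$\Sk^b(M)=\bigoplus_a\Sk^{a,b}(M)$, graded by the \emph{charge}
$a\in H_1(M;Z)$. The skein modules of all the groups $G/\Gamma$ are assembled
from these sectors. In Section~\ref{shift} we define a class $s\in H_1(M;Z)$
with $2s=0$.

\begin{theorem}\label{modular}
The function $(a,b)\mapsto\dim\Sk^{a+s,b+s}(M)$ is invariant under $SL_2(\Z)$.
In particular $\dim\Sk^{a,b}(M)=\dim\Sk^{b,-a}(M)$.
\end{theorem}

Invariance under one elementary matrix comes from the Galois symmetry
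$q\mapsto-q$. Invariance under the other is the following statement, whose proof
occupies most of the paper. A class $\alpha\in H^1(M;Z)$ acts on
$\Sk^{a,b}(M)$ by $\ee(\langle\alpha,a\rangle)$.

\begin{theorem}\label{witten}
If $\langle\alpha,b+s\rangle\neq0$ in $\Q/\Z$, then $\alpha$ has trace zero on
$\Sk^b(M)$.
\end{theorem}

\subsection{Motivation: Character field theories}
The character field theory of Ben-Zvi, Gunningham and Nadler~\cite{BGN} models a
dimensional reduction of Kapustin--Witten theory~\cite{KW}. Its value on a
surface $S$, the homology of the character stack, is a linearized form of the
space of states on $S\times S^1$. Skein modules model the states of the
unreduced theory, at a generic parameter and on an arbitrary 3-manifold. The
conjecture above is the prediction of $S$-duality for this model.

The confirmations reported in~\cite{J} concern special families of manifolds in
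type $A$, and proceed by computing both sides; see also~\cite{GJV}. An analogous
question for Donaldson--Thomas cohomology is studied in~\cite{BDIKP,Kau}.
Park~\cite{Park} proposes an analytic isomorphism realizing the duality.
Pei~\cite{Pei} argues from gauge theory that the dimensions often differ outside
type $A$; by Theorem~\ref{main} this does not happen in types $D$ and $E$.

\subsection{Gauge theory context and outline}
Theorem~\ref{witten} is a form of the Witten effect~\cite{W}. Tensoring a flat
connection of flux $b$ by $\alpha$ changes its Chern--Simons invariant by
$\pm\langle\alpha,b+s\rangle$. So if the skein module were graded by
Chern--Simons invariants, $\alpha$ would permute the summands without fixing
any. However, a skein module is not a module over the functions on the character
variety, and points at infinity may contribute to it.

We specialize to a root of unity of large order $\ell$, in the spirit of the
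theory of $p$-supports of $\cD$-modules~\cite{Ko}. A Rees construction then
expresses the skein module through coherent cohomology on a compactified
intersection of two Lagrangians (Section~\ref{roots}). In this compactification,
branches with different Chern--Simons invariants may meet. We show that the
relevant sheaf nevertheless splits along them, up to poles of order bounded
independently of $\ell$ (Section~\ref{split}). To do so we connect the two
Lagrangians by a chain of the cluster charts of Fock, Goncharov and
Shen~\cite{FG,GS} (Section~\ref{charts}). On a toric compactification of the
whole chain the Chern--Simons invariant is continuous (Section~\ref{CS}). This
last step is inspired by dilogarithm formulas such as Neumann's~\cite{N}.

\section{Charge and flux}
In this section we deduce Theorems~\ref{main} and~\ref{modular} from
Theorem~\ref{witten}.

\subsection{Preliminaries}\label{prelim}
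The category $\Rep_qG$ is graded by $Z$, so a graph with homogeneous colors
defines a 1-cycle with coefficients in $Z$. Represent $b$ by an oriented link
with components labeled by elements $b_j\in Z$. Following~\cite{J}, the space
$\Sk^b(M)$ is spanned by graphs in the complement of this link, with the extra
rule that passing a strand of degree $c$ through the $j$th component multiplies
a graph by $\ee((c,b_j))$. The charge of a graph is its homology class in $M$.

Choose a Heegaard splitting $M=N_1\cup_\Sigma N_2$ of genus $r-1\geq1$. Let
$\Sigma^\circ$ be the complement of two small discs in $\Sigma$, and choose
points $o,o'$, the \emph{gates}, on its two boundary circles. Set
\[
X=\Hom(\pi_1(\Sigma^\circ,\{o,o'\}),G)\simeq G^{2r},\qquad d=\dim X .
\]
The group $G\times G$ acts on $X$ by changing the framings at the gates.

Let $A$ be the internal, or stated, skein algebra of
$\Sigma^\circ$~\cite{AGS,BBJ,GJS}. It is spanned by graphs in
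$\Sigma^\circ\times[0,1]$ which may end above the gates, each end being labeled
by a vector. For any spine of $\Sigma^\circ$ with vertices at the gates, $A$ is
the corresponding \emph{graph algebra}. This is the tensor product of one copy
of $\cO_q(G)$ for each edge, with multiplication twisted by an $R$-matrix for
each pair of half-edges at the same gate. It quantizes $X$ and carries an action
of $U_q\mathfrak g$ for each gate.

The handlebodies define a right $A$-module $P_1$ and a left $A$-module $P_2$.
They quantize the subvarieties $L_i\simeq G^r$ of local systems which extend
over $N_i$. A class $\beta\in H^1(\Sigma^\circ,\{o,o'\};Z)$ acts on $X$ and on
$A$, and we write $P_i^\beta$ for the twisted modules. We fix a disc in $\Sigma$
containing both holes, which lifts classes on $\Sigma$ or $M$ to such relative
classes. If $\beta\in H^1(\Sigma;Z)$ is dual to a cycle representing $b$, then
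\begin{equation}\label{heegaard}
\Sk^b(M)\simeq P_1\ot_AP_2^\beta ,
\end{equation}
compatibly with the action of $H^1(M;Z)$.

For one gate and $\beta=0$ this is proved in~\cite{GJS}, and the argument is
unchanged here. By excision, the right side is the stated skein module of $M$
minus two balls. Sliding a strand over a boundary sphere shows that, as a
representation at either gate, it has trivial double braiding with every object.
It is therefore a trivial representation, and its invariants are $\Sk^b(M)$. If
instead $\beta$ is nonzero on a boundary circle, the double braiding would be a
nontrivial character of $Z$. This is impossible at generic $q$, so the tensor
product then vanishes.

\subsection{Global forms}
The following description of the one-form symmetry is in the spirit
of~\cite{J}.

\begin{proposition}\label{forms}
We have
$\Sk_{G/\Gamma}(M)\simeq\bigoplus_{b\in H_1(M;\Gamma)}\Sk^b(M)^{H^1(M;\Gamma)}$.
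\end{proposition}

\begin{proof}
Put $E=H^1(\Sigma^\circ,\{o,o'\};\Gamma)$ and $E_i=H^1(N_i,\{o,o'\};\Gamma)$.
The algebra and modules attached to $G/\Gamma$ are $A^E$ and $P_i^{E_i}$. The
holonomy matrices of the edges of a spine are invertible, so $A$ is strongly
graded by the characters of $E$. Hence taking invariants identifies
$E$-equivariant $A$-modules with $A^E$-modules, compatibly with tensor products.
The module $P_i^{E_i}$ corresponds to $\bigoplus_{\beta\in E/E_i}P_i^\beta$.
Thus
\[
\Sk_{G/\Gamma}(M)\simeq\bigoplus_{\beta\in E/(E_1+E_2)}
(P_1\ot_AP_2^\beta)^{E_1\cap E_2}.
\]
Only classes $\beta$ which extend over $\Sigma$ contribute. By Mayer--Vietoris
they form $H^2(M;\Gamma)=H_1(M;\Gamma)$, and $E_1\cap E_2$ acts through its
quotient $H^1(M;\Gamma)$.
\end{proof}

Twisted skein modules of a product of groups are tensor products. So for $n=|Z|$
the space $\Sk^{a,b}(M)^{\ot n}$ is a summand of the skein module of $G^n/Z$,
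with $Z$ embedded diagonally. It follows from~\cite{GJS} that
$\delta(a,b)=\dim\Sk^{a,b}(M)$ is finite.

\subsection{Shifting the flux}\label{shift}
Present $M$ by surgery on a link $J=J_1\cup\dots\cup J_m$ in $S^3$ with even
framings~\cite{Kap}, and let $\sL$ be the linking matrix. Then
$H_1(M;Z)=Z^m/\sL Z^m$, and its dual $H^1(M;Z)$ is the kernel of $\sL$ on $Z^m$.
As $\sL$ has even diagonal, the function
\[
f:Z^m\to\Q/\Z,\qquad f(x)=\tfrac12(x,\sL x)
\]
is well defined. Its restriction to $\ker\sL$ is a character of order at most
two. This character is the class $s$.

\begin{proposition}\label{galois}
We have $\delta(a,b)=\delta(a,b+a+s)$.
\end{proposition}

\begin{proof}
Consider the substitution $v\mapsto e^{\pi i/2|Z|}v$, which does not change
dimensions. It multiplies the quadratic form $q^{(\lambda,\lambda)}$ on $\sP$ by
$\ee((\lambda,\lambda)/2)$. Since $\sQ$ is even, this factor descends to $Z$,
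where it defines a pointed braided category $\cC$. Now $\Rep_qG$ is the category
of finite dimensional Yetter--Drinfeld modules over the Nichols algebra of the
simple roots, taken in the braided category of $\sP$-graded spaces~\cite{Maj}.
The latter category is determined by its quadratic form. So the substitution
replaces $\Rep_qG$ by $\bigoplus_{c\in Z}(\Rep_qG)_c\boxtimes\cC_c$. This is a
ribbon equivalence for a ribbon structure on $\cC$ with twists
$\pm\ee((c,c)/2)$.

The module $\Sk^b(M)$ is the skein module of $S^3\setminus J$ modulo handle
slides, where sliding a strand of degree $c$ over $J_j$ carries the factor
$\ee((c,b_j))$. A graph colored by the new category is a graph $\gamma$ colored
by $\Rep_qG$, together with a $\cC$-coloring of the same degrees. Evaluating the
latter in $S^3$ gives a scalar $\theta(\gamma)$, and
$\gamma\mapsto\theta(\gamma)\gamma$ identifies the two skein modules of
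$S^3\setminus J$.

Lift $a$ and $s$ to $Z^m$. If $\gamma$ has charge $a$, its vector of linking
numbers with $J$ is $a+\sL x$ for some $x$. A slide replaces $x$ by $x+ce_j$ and
multiplies $\theta$ by
\[
\ee\big(\tfrac12\sL_{jj}(c,c)+(c,a_j+(\sL x)_j)\big);
\]
the signs in the twists disappear because $\sL_{jj}$ is even. The quantity
$(s,x)-f(x)$ depends only on $\sL x$, so we may multiply $\theta(\gamma)$ by
$\ee((s,x)-f(x))$. A slide now changes $\theta$ by $\ee((c,a_j+s_j))$. Thus our
identification shifts the flux by $\pm(a+s)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{modular} and~\ref{main}]
By Theorem~\ref{witten}, the Fourier transform of $a\mapsto\delta(a,b)$ is
supported on the annihilator of $b+s$. Hence $\delta(a,b)=\delta(a+b+s,b)$.
Together with Proposition~\ref{galois}, this gives invariance under the two
elementary matrices in the coordinates $(a+s,b+s)$. These generate $SL_2(\Z)$,
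and Theorem~\ref{modular} follows since $2s=0$.

Let $I(\Gamma)$ and $k(\Gamma)$ be the image and kernel of
$H_1(M;\Gamma)\to H_1(M;Z)$. The annihilator of $H^1(M;\Gamma)$ is
$I(\Gamma^\perp)$, so Proposition~\ref{forms} gives
\[
\dim\Sk_{G/\Gamma}(M)=|k(\Gamma)|\sum_{a\in I(\Gamma^\perp),\ b\in I(\Gamma)}
\delta(a,b).
\]
By Theorem~\ref{modular} the sum is symmetric in $\Gamma$ and $\Gamma^\perp$.
A cyclic summand $\Z/n$ of $H_1(M;\Z)$ contributes $(\Gamma\cap nZ)/n\Gamma$ to
$k(\Gamma)$. Its contribution to $k(\Gamma^\perp)$ is dual to
$\{z:nz\in\Gamma\}/(\Gamma+Z[n])$, which multiplication by $n$ identifies with
the same group. So $|k(\Gamma)|=|k(\Gamma^\perp)|$.
\end{proof}

It remains to prove Theorem~\ref{witten}. Traces multiply over simple factors,
so we assume from now on that $G$ is simple and $Z\neq0$. We fix $\alpha$ and
$\beta$, and write $P_2$ and $L_2$ for $P_2^\beta$ and $\beta L_2$.

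\section{Roots of unity}\label{roots}
Here we set up the specialization to roots of unity and the compactifications
attached to the two handlebodies.

\subsection{Quantum Frobenius}
Lusztig's form of $\cO_q(G)$ gives free $\C[v^{\pm1}]$-forms of $A$ and $P_i$.
We extend scalars to a finitely generated Dedekind subring $R\subset\Bbbk$,
which we enlarge finitely many times without comment. A \emph{special point} is
a closed point $\zeta$ of $\operatorname{Spec}R$ at which $v$ has prime order
$\ell\equiv1$ modulo $2|Z|$. There are infinitely many, and a subscript $\zeta$
denotes specialization. \emph{Every assertion about special points is meant for
all but finitely many of them.}

We use the following principle repeatedly. If $B$ is a Noetherian $R$-algebra,
the $R$-torsion of a finitely generated $B$-module is killed by one nonzero
element of $R$. So the module becomes flat after enlarging $R$. Consequently any
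given exact sequence of finitely generated modules stays exact at $\zeta$. In
particular, injective maps stay injective.

We recall the standard facts about quantum Frobenius~\cite{Lus,DL,GaJS}. At
$\zeta$ there is a tensor functor $\Rep G\to\Rep_\zeta G$ whose image has
trivial twist and braids trivially with every object. Graphs colored by this
image form a central subalgebra $\cO(X)\subset A_\zeta$, which acts on
$P_{i,\zeta}$ through $\cO(L_i)$. The algebra $A_\zeta$ is locally free of rank
$\ell^d$ over $\cO(X)$. By our congruence on $\ell$, the inclusion is compatible
with the actions of $\alpha$ and $\beta$.

At each gate the divided powers $E_j^{(\ell)},F_j^{(\ell)}$ act locally
nilpotently on $A_\zeta$. They satisfy the Leibniz rule over the action of the
Chevalley generators on $\cO(X)$. Composing their exponentials, we obtain:

\begin{lemma}\label{lift}
The action on $\cO(X)$ of each element of $G\times G$ lifts to a semilinear
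automorphism of the $\cO(X)$-module $A_\zeta$ which preserves every subspace
stable under the two quantum groups.
\end{lemma}

\subsection{Rees constructions}
Let $F_n\cO_q(G)$ consist of the matrix coefficients of modules whose weights
lie in the convex hull of the Weyl orbit of $2n\rho$. Classically, the
$\operatorname{Proj}$ of the Rees algebra is the normalization $\ol G$, in $G$,
of the wonderful compactification. For every dominant $\lambda$ the map
$G\to\mathbb P(\operatorname{End}V_\lambda)$ extends to $\ol G$. Given a graph
algebra and a subset of its edges, we filter the algebra by imposing $F_n$ on
the chosen edges and no condition on the others.

\begin{lemma}\label{noeth}
These Rees algebras, and tensor products of them and their opposites, are
finitely generated and Noetherian. At $\zeta$ each is finite over the classical
Rees algebra, embedded centrally with degrees multiplied by $\ell$.
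\end{lemma}

\begin{proof}
Let $\cF=\bigoplus_\lambda\nabla(\lambda)$ be the sum of the dual Weyl modules,
the quantum coordinate ring of the base affine space. Filter the Rees algebra by
the highest weights $\lambda_e$ on the edges. Filter again by a combination of
the heights of the weights on the half-edges, with coefficients strictly
monotone in the order at each gate. The twisting $R$-matrices become diagonal.
Up to a twist by a bicharacter, the associated graded algebra is the sum of the
spaces $\bigotimes_e\nabla(\lambda_e)\ot\nabla(\lambda_e^*)$ over the points
$((\lambda_e),n)$ of a rational polyhedral cone.

Since $\nabla(\lambda)\nabla(\mu)=\nabla(\lambda+\mu)$, this algebra is generated
by finitely many weight vectors. The $R$-matrix relations say that two of them
$q$-commute modulo products involving a generator of smaller total height than
either. The argument of~\cite[I.8.17]{BG} then gives a filtration whose graded
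algebra is a quotient of a skew polynomial ring over $R$. This applies equally
to tensor products, and proves the first assertion.

Taking invariants in $\cO_\zeta(G)$ first under the nilpotent part of the small
quantum group, we see that $\cF_\zeta$ is the space of sections of a vector
bundle on the classical base affine space. The boundary of that space in its
affine closure has codimension at least two. So $\cF_\zeta$ is finite over its
classical counterpart. The second assertion follows for the associated graded
algebra, by taking torus invariants, and hence for the Rees algebra.
\end{proof}

We need Serre vanishing with a bound independent of $\ell$. Write $H^j_+$ for
local cohomology at the irrelevant ideal.

\begin{lemma}\label{serre}
Let $B$ be a flat Noetherian $\mathbb N$-graded $R$-algebra with $B_0=R$, such
that $B_\zeta$ is finite over a finitely generated central graded subalgebra.
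For each $j$ there is an $n_0$, independent of $\zeta$, with
$H^j_+(B_\zeta)_n=0$ for $n\geq n_0$.
\end{lemma}

\begin{proof}
The right $B$-module $E=\Ext^j_B(R,B)$ is finitely generated. We may assume that
it is flat and that $E_\zeta=\Ext^j_{B_\zeta}(\C,B_\zeta)$. The latter is killed
by the central elements of positive degree, so it is finite dimensional. By
flatness $E_n=0$ for all $n\geq n_0$, for some $n_0$. Finally
$H^j_+(B_\zeta)=\varinjlim_m\Ext^j(B_\zeta/B_{\zeta,\geq m},B_\zeta)$, and each
$B_\zeta/B_{\zeta,\geq m}$ is an iterated extension of copies of $\C$ in
nonnegative degrees.
\end{proof}

\subsection{The compactification attached to a handlebody}
View $N_i$ as two balls, one at each gate, joined by $r$ tubes. For each tube
$e$ choose an arc $g_e$ from $o$ to $o'$ along it, and meridians $a_e$ and
$a'_e$ based at $o$ and $o'$. These can be drawn with disjoint interiors, and
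the $g_e,a_e$ form a spine. So $A$ is a quotient of the graph algebra of all
three families. Let $F^i$ be the image in $A$ of the filtration given by the
edges $g_e$, and let $\wt A_i\subset A[t_i]$ be its Rees algebra.

By the flatness principle $\wt A_{i,\zeta}\subset A_\zeta[t_i]$. This algebra is
finite over the homogeneous coordinate ring of
\[
\ol X_i=\text{the closure of }X\text{ in }\ol G^{\,r}\times G^{2r},
\]
where $X$ is embedded by the holonomies $(g_e;a_e,a'_e)$.

The module $P_i$ is free of rank one over the graph algebra of the $g_e$. The
meridians act by $R$-matrices, so they preserve its filtration. We obtain a Rees
module $\wt P_i$ over $\wt A_i$, to which Lemma~\ref{serre} applies. At $\zeta$
it is supported on the closure $\ol L_i\simeq\ol G^{\,r}$ of $L_i$, which is
projective. The group $G\times G$ and the class $\alpha$ act on $\ol X_i$ and
preserve $\ol L_i$.

\section{Cluster charts}\label{charts}
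Our aim in this section is to quantize each cluster torus of $X$ compatibly with
Frobenius.

\subsection{Classical charts}
Mark a boundary point on each side of each gate. The framing at a gate puts two
opposite decorated flags at these points. Let $X^\circ\subset X$ be the open set
where they are also opposite when compared the long way around the boundary
circle. It contains $L_1$ and $L_2$. After a choice of signs,
$X^\circ\times H^2$ is the moduli space $\mathcal A^\times$ of decorated twisted
local systems on $\Sigma^\circ$, the factor $H^2$ rescaling one decoration at
each gate. We use its cluster structure in the following form. It is due to Fock
and Goncharov~\cite{FG} in type $A$ and to Goncharov and Shen~\cite{GS} in
general; for regularity see~\cite{IOS}.

\begin{enumerate}
\item[(C1)] A triangulation, together with an apex and a reduced word for $w_0$
in each triangle, determines a cluster $(\bar x_j)_{j=1}^d$. Each variable is a
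\emph{tripod}: the value of an invariant functional on
$V_\mu\ot V_\lambda\ot V_\nu$ at the three decorated flags of a triangle. Either
the weight $\lambda$ at the apex is zero, or $\lambda=\varpi_i$. In the second
case, when the two flags of the base are in standard position, the variable is
the flag minor $\Delta_{u\varpi_i,\varpi_i}$ of the apex, with $u$ a prefix of
the word.
\item[(C2)] These clusters are related by mutations. The exchange quiver has
connected mutable part, and the frozen variables are those of the boundary.
\item[(C3)] All cluster variables are regular on $X^\circ$, and every regular
function is a Laurent polynomial in every cluster.
\end{enumerate}

Each cluster thus defines an open torus $T\subset X^\circ$. We write the mutation
at $k$ as $\bar x_k\bar x'_k=\bar m_k(1+\bar y_k)$, with monomials
$\bar m_k,\bar y_k$ in the other variables and $\bar y_k$ nonconstant.

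The ring $\cO(X^\circ)$ is factorial. A factor of a mutable variable $\bar x_k$
is a monomial, and its mutable exponents are nonnegative by (C3). So $\bar x_k$
is prime. Its divisor is birational to $\{\bar y_k=-1\}$, whence $\bar y_k$ has
primitive exponent. The classes $\alpha$ and $\beta$ rescale tripods. They
therefore preserve these divisors and fix each $\bar y_k$. By induction they act
on every cluster torus by translations.

We attach a triangulation to $N_i$. Cut $\Sigma^\circ$ along $r-1$ arcs at each
gate, joining its two marked points and separating the tubes. This leaves $r$
annuli. Cut each annulus into two quadrilaterals, each having all four marked
points as corners, and choose matching diagonals in the two. In each triangle
take as base the side which stays at one gate. Choose the reduced words so that
the two quadrilaterals are mirror images. Call the resulting torus the
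\emph{standard torus} of $N_i$.

\begin{lemma}\label{standard}
Let $T$ be the standard torus of $N_i$.
\begin{enumerate}
\item $L_i\cap T$ is cut out by equations $m=1$, where the $m$ are scalar
multiples of linearly independent characters.
\item There is a Zariski open set of \emph{generic} points in $\ol L_i$, meeting
every $G\times G$-orbit, with the following property. If $p\in X$ tends to a
generic point in $\ol X_i$, then eventually $p\in T$, and $m(p)\to1$ for each of
these equations.
\end{enumerate}
\end{lemma}

\begin{proof}
On $L_i$ the variables of the bases are constant, and matching variables of two
quadrilaterals are proportional. There remain $\dim G$ variables for each tube,
which restrict to nonzero generalized minors of $g_e$. So these equations define
a torus coset of the same dimension as its nonempty closed subset $L_i\cap T$.
This proves (1).

Call a point generic if none of these minors vanishes at its images in the
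spaces $\mathbb P(\operatorname{End}V_{\varpi_j})$. Since the $V_{\varpi_j}$ are
irreducible, every orbit contains such a point. The variables of the bases are
functions of the meridians alone. Any other tripod can be drawn with a single
leg through its tube. So it equals $\langle\xi,g_e\eta\rangle$ in a fundamental
representation, where $\xi$ is a polynomial function of the meridians at $o$ and
$\eta$ of those at $o'$. As $p$ tends to a generic point the meridians converge.
The ratio of the tripod to the corresponding minor of $g_e$ then tends to $1$.
\end{proof}

\subsection{Quantum charts}
We normalize the Poisson bracket on $X$ obtained from $A$ by $q=e^{\hbar/2}$.

\begin{proposition}\label{qcharts}
\begin{enumerate}
\item On every cluster torus the bracket is log-canonical and nondegenerate. For
mutable $k$ we have $\{\bar y_k,\bar x_j\}=\pm\delta_{jk}\bar y_k\bar x_j$, with
a sign independent of $k$.
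\item For every cluster torus $T$ there is a quantum torus
$\TT=R\langle x_j^{\pm1}\rangle$ with $A\subset\TT\subset\Frac A$, and an
identification of the center of $\TT_\zeta$ with $\cO(T)$ which extends the map
$\cO(X)\to A_\zeta\to\TT_\zeta$ and makes $x_j^\ell$ a nonzero multiple of
$\bar x_j$.
\item For a standard torus, $\TT$ may be taken to be the Ore localization of $A$
at elements $x_j\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a standard torus $T$.

\emph{Step 1: quantum tripods.} Draw a tripod in $\Sigma^\circ$, with an
invariant functional $\psi$ on a product of three Weyl modules at its center.
Label its ends by highest weight vectors on one side of a gate and by lowest
weight vectors on the other. We choose the sides so that the $R$-matrix acts by
a scalar on every pair of ends. Tripods in different triangles then commute up
to a power of $v$.

Within a triangle, products of extremal vectors lie in Cartan components, so a
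product of tripods is a tripod. Send $\psi$ to
$\psi(v^+_\mu\ot-\ot v^-_\nu)\in\cF$, where $v^\pm$ are highest and lowest weight
vectors, again placed so that the $R$-matrices act diagonally. This map is
multiplicative up to powers of $v$. For fixed $\lambda,\mu,\nu$ it is injective,
also at $\zeta$, because $v^+_\mu\ot v^-_\nu$ generates the tensor product of the
two Weyl modules~\cite[23.3]{Lus}.

For the weights in (C1), the image lies in an extremal weight space. So the
space of invariants is a line, and it gives an element $x_j\in A$ which reduces
to $\bar x_j$ at $v=1$. Extremal vectors for prefixes of one reduced word commute
up to powers of $v$~\cite[Theorem 10.2]{BZ}. Hence so do all the $x_j$. At
$\zeta$, both $x_j^\ell$ and $\bar x_j\in\cO(X)$ correspond to nonzero vectors of
the same extremal weight, so they are proportional.

\emph{Step 2: the bracket.} By Step 1 the bracket is log-canonical on $T$. At
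the trivial local system the meridians $a_e$ Poisson commute, and they generate
the translations of the $g_e$. So the bracket is nondegenerate there, and hence
on $T$. For $j\neq k$, regularity of $\{\bar x_j,\bar x'_k\}$ along
$\bar x_k=0$ forces $\{\bar y_k,\bar x_j\}=0$. Write
$\{\bar y_k,\bar x_k\}=d_k\bar y_k\bar x_k$. Skew symmetry and connectedness of
the quiver show that all $d_k$ are equal.

To find their value, take a quadrilateral whose two words begin at the diagonal
with the same letter $i$. Write $\varpi=\varpi_i$. The exchange relation at the
diagonal is~\cite[Theorem 1.17]{FZ}
\[
\Delta_{\varpi,\varpi}\Delta_{s_i\varpi,s_i\varpi}
=\Delta_{s_i\varpi,\varpi}\Delta_{\varpi,s_i\varpi}
+\prod_{j\sim i}\Delta_{\varpi_j,\varpi_j},
\]
where the subscripts are the weights at the two ends of the diagonal. By Step 1,
the commutation factor of $\Delta_{\varpi,\varpi}$ with a minor
$\Delta_{\lambda,\mu}$ in an adjacent triangle is
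$q^{\pm(\varpi,\lambda-\mu)}$, with opposite signs for the two triangles. The
total for $y_k$ is $q^{\pm2}$, so $d_k=\pm1$. These properties are preserved by
mutation, and (1) follows.

\emph{Step 3: localization.} Let $\TT$ be the quantum torus on the $x_j$. By
nondegeneracy $\TT_\zeta$ is an Azumaya algebra of rank $\ell^d$ over $\cO(T)$.
So the map $\TT_\zeta\to A_\zeta\ot_{\cO(X)}\cO(T)$, between locally free modules
of equal rank, is an isomorphism.

Filter $A$ using all the edges of a spine, and let $u\in A$ have degree $n$. By
Lemma~\ref{noeth}, $u_\zeta$ satisfies an equation
$u_\zeta^N+f_1u_\zeta^{N-1}+\dots+f_N=0$, where $f_h\in\cO(X)$ has classical
degree at most $hn/\ell$. The exponents of $f_h$ in $\TT_\zeta$ are therefore
bounded by a fixed multiple of $hn$. Applying the monomial valuations of
$\TT_\zeta$, we find that the exponents of $u_\zeta$ are bounded independently
of $\zeta$. Hence, for a fixed monomial $x^m$, the element $x^mu$ lies at every
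$\zeta$ in the span of a fixed finite set of monomials with nonnegative
exponents. As $A$ is free, the same holds over $\Bbbk$. The algebra $A$ is a
domain, being a free deformation of $\cO(X)$, and it is finitely generated. It
follows that $\TT$ is its Ore localization. This proves (3), and (2) for $T$.

\emph{Step 4: one mutation.} Work over $\Bbbk$. Fix a mutable $k$, put $x=x_k$,
and let $y\in\TT$ be a monomial with the exponent of $\bar y_k$. Let
$B\subset\TT$ be generated by $A$ and the $x_j^{-1}$ with $j\neq k$. It does not
contain $x^{-1}$, as one sees at $\zeta$ along the divisor $\bar x_k=0$.

The joint eigenspaces of conjugation by the $x_j$, $j\neq k$, are the monomial
multiples of $\Bbbk[y^{\pm1}]$, since $y$ is primitive. The algebra $B$ is the
sum of its intersections with them. The polynomials $p$ with $x^{-1}p(y)\in B$
form a proper ideal, so they have a common root $y_0\neq0$. If
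$u=x^{-n}p(y)\in B$, then $x^hux^{n-1-h}\in B$ for $0\leq h<n$. So $p$ vanishes
at the $n$ points $q^{\pm2h}y_0$, with one fixed sign. This says that $B$ lies in
the algebra $B'$ generated by $x$, by $x'=x^{-1}(1-y/y_0)$, and by the
$x_j^{\pm1}$ with $j\neq k$.

The exponents of the $\bar y_k$ are linearly independent. So we can rescale the
$x_j$ so that, for all $k$ at once, $x'$ is up to a monomial the quantum mutation
of $x_k$ in the sense of~\cite{BZ}. Let $y_k$ be the normalized quantum exchange
monomial. At $\zeta$ the $q$-binomial formula shows that $x'^\ell$ is a multiple
of $x^{-\ell}(1+y_k^\ell)$. Since $\bar x_k'$ lies in $B'_\zeta$, the element
$1+y_k^\ell$ divides $1+\bar y_k$. Therefore $y_k^\ell=\bar y_k$.

\emph{Step 5: all mutations.} By Step 2 we have a quantum seed. By Step 4, $A$
lies in its quantum torus and in all the adjacent ones. The quantum Laurent
phenomenon~\cite[Theorem 5.1]{BZ} states that it then lies in the quantum torus
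of every seed obtained by mutation. The identities $y_k^\ell=\bar y_k$ and the
$q$-binomial formula show inductively that the $\ell$th powers of the quantum
variables are multiples of the classical ones, and that these identities
persist. Compatibility with $\cO(X)$ passes from one torus to the next, because
both maps from $A_\zeta$ factor through the algebra $B'_\zeta$ of that mutation,
which embeds in both tori.
\end{proof}

\section{The Chern--Simons invariant}\label{CS}
We now define a Chern--Simons invariant on a toric model of $L_1\cap L_2$,
including its points at infinity.

\subsection{The prequantum line bundle}
The inverse of the Poisson bracket is a closed 2-form on every cluster torus.
These cover $X^\circ$ up to codimension two, so the form is regular on $X^\circ$.
Subtract its part involving only frozen variables, in one cluster, and call the
result $\omega$. It is translation invariant on every cluster torus. By
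Proposition~\ref{qcharts}(1), its coefficients in the
$d\log\bar x_j\wedge d\log\bar x_k$ of the chosen cluster are, up to sign,
entries of the exchange matrix.

The mutable variables are distinct primes, so there is an exact sequence
\[
H_2(T)\to H_2(X^\circ)\to\Z^{\mathrm{mutable}}\to H_1(T)\to H_1(X^\circ)\to0
\]
in which the map to $H_1(T)$ is the coordinate inclusion. It has two
consequences. The periods of $\omega$ lie in $(2\pi i)^2\Z$, and $H_1(X^\circ)$
is detected by the winding numbers of the frozen variables. Let $\cL$ be a line
bundle on $X^\circ$ with a connection of curvature $\omega/2\pi i$.

The subvariety attached to any handlebody is simply connected. It is Lagrangian,
since it has half the dimension and its ideal deforms to a one-sided ideal. So
$\cL$ has a nonzero flat section over it. Fix such sections over $L_1$ and
$L_2$. A path $\gamma$ from $L_1$ to $L_2$ then has a holonomy
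$\hol(\gamma)\in\C^\times$. The frozen variables take the same constant values on
$L_1$ and $L_2$, so they have winding numbers along $\gamma$.

From now on we use a Heegaard splitting adapted to the surgery link $J$. Enlarge
$J$ to a connected graph in $S^3$ with regular neighborhood $N_0$ and with
complement a handlebody $N_2$. Let $N_1$ be the handlebody obtained from $N_0$ by
surgery on $J$.

\begin{lemma}\label{csshift}
If the frozen variables have winding number zero along $\gamma$, then
$\hol(\alpha\gamma)=\chi\hol(\gamma)$, where
$\chi=\ee(\pm\langle\alpha,b+s\rangle)$.
\end{lemma}

\begin{proof}
The ratio is parallel transport in the flat bundle $\alpha^*\cL\ot\cL^{-1}$, so
it is the same for all such paths. We compute it on the torus
$H^1(\Sigma;H)\subset X^\circ$. The $H$-local systems on $\Sigma^\circ$ are the
fixed locus of an action of $H$ preserving the bracket. So the restriction of the
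symplectic form to them is computed from the Cartan part $q^{(\lambda,\mu)}$ of
the $R$-matrix. Thus on the universal cover $H^1(\Sigma;\mathfrak h)$, the form
$\omega/(2\pi i)^2$ is, up to sign, the cup product $\langle\,,\rangle$ defined
using $(\,,)$.

Lift $\beta$ to $\wt\beta\in H^1(\Sigma;\sP)$, and the restrictions of $\alpha$
to $\alpha_i\in H^1(N_i;\sP)$. Let $\gamma$ be the segment from $0$ to
$\wt\beta$. Join the ends of $\gamma$ and $\alpha\gamma$ by segments in the
directions $\alpha_1$ and $\alpha_2$, which lie in $L_1$ and $L_2$. Upstairs, the
resulting loop is closed by the vector $\alpha_1-\alpha_2\in H^1(\Sigma;\sQ)$,
and then bounds a parallelogram and a triangle. So the ratio is
\[
\ee\big(\pm\langle\alpha_2,\wt\beta\rangle
\pm\tfrac12\langle\alpha_1,\alpha_2\rangle\big)
\]
times the holonomy around the closed geodesic $\pm(\alpha_1-\alpha_2)$ through
the identity.

Choose a symplectic basis $(\mu_j,\lambda_j)$ of $H_1(\Sigma)$ in which the
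$\mu_j$ are meridians of $N_0$ and, for $j\leq m$, the pair $(\mu_j,\lambda_j)$
is the meridian and framing curve of $J_j$. Lift $\alpha$ to $x\in\sP^m$. Let
$\alpha_2$ take the value $x_j$ on $\mu_j$ for $j\leq m$, and zero on the other
$\mu_j$. For $j\leq m$ its value on $\lambda_j$ is $(\sL x)_j\in\sQ$. Define
$\alpha_1$ by replacing these $m$ values by zero. Then $\alpha_1-\alpha_2$
extends over $N_0$, so the geodesic lies in the Lagrangian of $N_0$ and has
trivial holonomy. Finally
$\frac12\langle\alpha_1,\alpha_2\rangle\equiv f(x)\equiv\langle\alpha,s\rangle$
and $\langle\alpha_2,\wt\beta\rangle\equiv\pm\langle\alpha,b\rangle$ modulo $\Z$.
\end{proof}

\subsection{Extension to infinity}\label{toric}
Choose a chain of mutations $T_0,T_1,\dots,T_k$ from the standard torus of $N_1$
to that of $N_2$, and put $\bT=\prod T_i$. Consider the subvarieties
\[
\Lambda_0=L_1\cap T_0,\qquad
\Lambda_i=T_{i-1}\cap T_i\subset T_{i-1}\times T_i\quad(1\leq i\leq k),\qquad
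\Lambda_{k+1}=L_2\cap T_k .
\]
Each is cut out by equations $m=1$ and at most one equation $m+m'=1$, in
monomials with linearly independent exponents. Choose a lattice polytope $\Pi$,
with $0$ in its interior, whose toric variety $\ol\bT$ is smooth and makes all
the maps $(1:m)$ and $(1:m:m')$ regular. Let $Y_0\subset\ol\bT$ be the closed set
on which all the homogenized equations hold. It is stable under $\alpha$.

\begin{proposition}\label{cstoric}
There is a locally constant function $c:Y_0\to\C^\times$ with
$c\circ\alpha=\chi c$.
\end{proposition}

\begin{proof}
Let $U$ be a small coordinate polydisc around $z\in Y_0$. We first move the
projections of a point $p\in U\cap\bT$ to points $\rho_i(p)\in\Lambda_i$, by
rescaling monomials independently. For an equation $m=1$, rescale $m$ by
$m^{-1}$. Divide a trinomial equation by one of its terms to write it as
$n+n'=1$, with $n,n'$ holomorphic on $U$ and $n(z)\neq0$, and rescale $n$ by
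$(1-n')/n$. These factors are holomorphic on $U$ and equal to $1$ on $Y_0$. Hence
in $T_i$ we have $\rho_{i+1}=\rho_i\exp\eta_i$, where $\eta_i$ is holomorphic on
$U$ and vanishes on $Y_0$.

The segments $\tau\mapsto\rho_i\exp(\tau\eta_i)$, for $0\leq\tau\leq1$, join to
form a path $\gamma(p)$ in $X^\circ$ from $L_1$ to $L_2$. Put
$h(p)=\hol(\gamma(p))$. If $\omega_i$ is the constant form defined by $\omega$ on
the Lie algebra of $T_i$, then
\[
d\log h=\pm\frac1{2\pi\sqrt{-1}}\sum_i
\omega_i\big(\eta_i,\ d\log\rho_i+\tfrac12d\eta_i\big).
\]
This is a closed logarithmic 1-form on $U$ whose coefficients, in a logarithmic
frame, vanish on $Y_0$. Its residues are constants which vanish at $z$, so they
are zero. Thus $h$ extends to a nowhere zero holomorphic function on $U$. The
form restricts to zero on each smooth stratum of the intersection of $Y_0$ with a
torus orbit. So $h$ is locally constant on $Y_0\cap U$.

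Two choices of the $\rho_i$ give points joined in $\Lambda_i$ by a path whose
length, in logarithmic coordinates, tends to zero as $p$ tends to $Y_0$; on the
line $m+m'=1$ one interpolates linearly. The two paths $\gamma(p)$ then cobound,
relative to $L_1$ and $L_2$, a surface whose area tends to zero. So the functions
$h|_{Y_0}$ glue to a function $c$. The translation $\alpha$ carries a choice at
$z$ to a choice at $\alpha z$, and the frozen variables are nearly constant along
$\gamma(p)$. Lemma~\ref{csshift} gives $c\circ\alpha=\chi c$.
\end{proof}

\section{Splitting the skein module}\label{split}
In this section we prove Theorem~\ref{witten}. We regard the skein module as
$P_1\ot_AA\ot_AP_2$ and split the middle factor.

\subsection{The diagonal bimodule}
Let $D=\bigoplus_{m,n}(F^1_mA)(F^2_nA)\,t_1^mt_2^n$, a cyclic
$(\wt A_1,\wt A_2)$-bimodule, and put $t=t_1t_2$. At $\zeta$, a finitely
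generated bigraded bimodule defines a coherent sheaf on $\ol X_1\times\ol X_2$
for each bidegree, using the components in degrees congruent to it modulo
$\ell$. We pass to analytic sheaves, and write $\cD$ for the bigraded sheaf
obtained from $D$.

Since $D_\zeta\subset A_\zeta[t_1,t_2]$, the sheaf $\cD$ is a module over the
reduced closure $\ol\Delta$ of the diagonal $X\subset\ol X_1\times\ol X_2$. Set
\[
K=\ol\Delta\cap(\ol L_1\times\ol L_2),
\]
and let $K^\nu$ be its preimage in the normalization of $\ol\Delta$. Both are
compact. A locally constant function $c$ on $K^\nu$ extends to a neighborhood.
For each value $\kappa$, let $e_\kappa$ be the characteristic function of
$\{c=\kappa\}$. Since $X$ is smooth, $e_\kappa$ is a meromorphic function on
$\ol\Delta$ near $K$, with poles only along $t=0$. So it acts on $\cD[t^{-1}]$.

\begin{proposition}\label{almost}
There are a locally constant function $c:K^\nu\to\C^\times$ with
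$c\circ\alpha=\chi c$, and an integer $C$ independent of $\zeta$, such that
$t^Ce_\kappa\cD\subset\cD$ near $K$ for all $\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: the chain.} Let $\TT_0,\dots,\TT_k$ be quantum tori as in
Proposition~\ref{qcharts}(2). Put $\TT_{-1}=\TT_{k+1}=A$ and
$T_{-1}=T_{k+1}=X$. The tensor product over $R$
\[
W=\bigotimes_{i=0}^{k+1}(\TT_{i-1}\ot_A\TT_i)
\]
has commuting bimodule structures over $A$ and over
$\TT_0\ot\dots\ot\TT_k$. It is generated by $w_0=1\ot\dots\ot1$. Let $\sigma_j$
be the operators of conjugation by the generators of the $\TT_i$,
$0\le i\le k$; they commute with each other. Set
\[
W_{m,n,N}=F^1_mA\cdot\Big(\sum_{u\in N\Pi}x^uR[\sigma_j^{\pm1}]w_0\Big)\cdot F^2_nA .
\]
The triply graded Rees module $\wt W$ is cyclic over the algebra generated by
$\wt A_1\ot\wt A_2^{op}$, the $\sigma_j^{\pm1}$, and the quantum homogeneous
coordinate ring $B$ of $\ol\bT$. This algebra is Noetherian by Lemma~\ref{noeth}
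and the Hilbert basis theorem.

Let $Q_N$ be the quotient of $\wt W_{\bullet,\bullet,N}$ by the images of the
$\sigma_j-1$. It is a finitely generated $(\wt A_1,\wt A_2)$-bimodule. Setting
$t_1=t_2=1$ and passing to the colimit in $N$ gives
$\TT_0\ot_A\dots\ot_A\TT_k$, in which $w_0$ commutes with $A$. As $A$ is finitely
generated, for large $N$ the element $w_0$ defines a map of bimodules
\[
\iota:D[t^{-1}]=A[t_1^{\pm1},t_2^{\pm1}]\longrightarrow Q_N[t^{-1}].
\]
It is injective, as one sees by multiplying out in $\Frac A$.

Take a long partial resolution of $\wt W$ by finite free graded modules. It stays
exact at $\zeta$, and its terms are sums of copies of $B_\zeta$ with bounded
shifts. By Lemma~\ref{serre}, the local cohomology of $\wt W_\zeta$ in the
direction of $\ol\bT$ vanishes in all large degrees $N$, uniformly in $\zeta$.
We fix such an $N$ and write $Q=Q_N$.

Let $\ol Q$ be the image of $Q$ in $Q[t^{-1}]$. The bimodule $\iota^{-1}(\ol Q)$
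is finitely generated, so for some $C$ we have
\begin{equation}\label{ar}
t^C\iota^{-1}(\ol Q)\subset D .
\end{equation}
The element $t$ is injective on $\ol Q$ and on
$\ol Q/(\ol Q\cap\operatorname{im}\iota)$, and remains so at $\zeta$. Hence
$\iota$ is injective and~\eqref{ar} holds at $\zeta$, with the same $C$.

\emph{Step 2: splitting $Q$.} The module $W_\zeta$ is supported on the tuples
$(p_0,\dots,p_{k+1})$ with $p_i\in T_{i-1}\cap T_i$. We record such a tuple by
\[
(p_0,p_{k+1})\in X\times X,\qquad(p_1,\dots,p_{k+1})\in\bT,\qquad
(p_{i+1}/p_i)_{i=0}^k\in\bT ,
\]
where the $i$th ratio is taken in $T_i$. The coordinates of the last point are
the central elements $\sigma_j^\ell$. By flatness $\wt W_\zeta$ has no torsion
for the three Rees parameters. So the sheaves it defines are supported on the
closure of the set of tuples in $\ol X_1\times\ol X_2\times\ol\bT\times\bT$. Let
$Y$ be the part of this closure on which the last coordinate is $1$.

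The Koszul complex of the $\sigma_j-1$ on these sheaves is exact away from $Y$,
and $Y$ is proper over $\ol X_1\times\ol X_2$. By the choice of $N$, the sheaf
$\cQ$ defined by $Q_\zeta$ is the zeroth derived direct image of this complex.

Suppose that $w\in K$ is generic, meaning that both its components are. A point
of $Y$ over $w$ is a limit of tuples in which the ratios $p_{i+1}/p_i$ tend to
$1$. Each $p_i$ with $1\leq i\leq k$ lies in $\Lambda_i$, and
Lemma~\ref{standard}(2) applies to $p_0$ and $p_{k+1}$. So the fiber $Y_w$ is
contained in $Y_0$. By properness and Proposition~\ref{cstoric}, the part of $Y$
over a small neighborhood $U$ of $w$ is a disjoint union of open sets
$Y_\kappa$, with $c=\kappa$ on $Y_w\cap Y_\kappa$. The complex decomposes
accordingly. We obtain idempotents $\epsilon_\kappa$ of $\cQ|_U$ which commute
with $t_1$ and $t_2$.

Let $X'=\bigcap T_i$. Over a diagonal point $p\in X'$ the fiber of $Y$ is the
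single constant tuple, because $p_0\to p$ forces $p_i\to p$ for each $i$ in turn.
Each local branch of $\ol\Delta$ at $w$ meets $X'$ in a connected set, so it
lifts to a single $Y_\kappa$. This defines a locally constant function $c$ on the
generic part of $K^\nu$, with $c\circ\alpha=\chi c$. Over the points of $X'$ in
$U$ we have
\begin{equation}\label{compare}
\epsilon_\kappa\iota=\iota e_\kappa .
\end{equation}

\emph{Step 3: comparison.} We claim that~\eqref{compare} holds on all of $U$. By
Lemma~\ref{standard}(2) we may assume that $U\cap(X\times X)$ lies in
$T_0\times T_k$. By Proposition~\ref{qcharts}(3), the restriction of $\cQ$ to
$T_0\times T_k$ is the specialization of a finitely generated module over a
quantum torus of rank $2d$ with nondegenerate commutation matrix.

The global dimension of a quantum torus over a field is the maximal rank of a
commutative sublattice~\cite{Br}. Over $\Bbbk$ it is therefore $d$. A projective
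resolution of length $d$ is defined over $R$ and specializes. So
$\cQ|_{T_0\times T_k}$ has projective dimension at most $d$, and has no nonzero
subsheaf with support of dimension less than $d$. The image of
$\epsilon_\kappa\iota-\iota e_\kappa$ is supported on $X\setminus X'$, which has
dimension less than $d$. This proves the claim.

Since $\epsilon_\kappa$ preserves $\cQ$, equations~\eqref{compare}
and~\eqref{ar} give $t^Ce_\kappa\cD\subset\cD$ near $w$.

\emph{Step 4: the remaining points.} For any $w\in K^\nu$, the elements
$g\in G\times G$ for which $gw$ is generic form a nonempty Zariski open set. It
is connected, so $c(w)=c(gw)$ extends $c$ to an invariant locally constant
function on $K^\nu$. We still have $c\circ\alpha=\chi c$. Each component of
$D_\zeta$ is stable under the quantum groups. So by Lemma~\ref{lift} there is an
isomorphism $g^*\cD\simeq\cD$ commuting with $t$. It transports the inclusion
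$t^Ce_\kappa\cD\subset\cD$ from the generic points to all points of $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{witten}}
Let $S_n$ be the component of bidegree $(n,n)$ of
$\wt P_1\ot_{\wt A_1}D\ot_{\wt A_2}\wt P_2$. It is a finite $R$-module with an
action of $\alpha$, and by~\eqref{heegaard}
\[
\Sk^b(M)=\varinjlim_n S_n\ot_R\Bbbk ,
\]
the transition maps being multiplication by $t$.

Compute the derived tensor product using a long partial resolution of $D$ by
finite free bimodules. This gives a complex whose terms are finite sums of shifts
of $\wt P_1\ot\wt P_2$. At $\zeta$ the associated sheaves live on the projective
variety $\ol L_1\times\ol L_2$. By Lemma~\ref{serre} there is an $n_0$,
independent of $\zeta$, such that in bidegree $(n,n)$ with $n\geq n_0$ these
sheaves have no higher cohomology and their sections are the original terms.
By GAGA, $S_{n,\zeta}$ is the zeroth hypercohomology of the derived tensor
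product of $\cD$ with the analytic sheaves defined by $\wt P_1$ and $\wt P_2$.

That complex is supported on $K$. Near $K$, the maps $t^Ce_\kappa$ of
Proposition~\ref{almost} are endomorphisms of the bimodule $\cD$. So for
$n\geq n_0$ they induce maps $E_\kappa:S_{n,\zeta}\to S_{n+C,\zeta}$ which commute
with $t$ and satisfy
\[
\sum_\kappa E_\kappa=t^C,\qquad
E_\kappa E_{\kappa'}=\delta_{\kappa\kappa'}t^CE_\kappa,\qquad
\alpha E_\kappa\alpha^{-1}=E_{\chi^{\pm1}\kappa}.
\]

Since $\Sk^b(M)$ is finite dimensional, we can fix $n\geq n_0$ such that
$S_n\ot\Bbbk$ maps onto it. Fix $n'\geq n+2C$ such that the kernel of
$S_{n+2C}\ot\Bbbk\to\Sk^b(M)$ dies in $S_{n'}\ot\Bbbk$. Consider the finitely
many maps $S_j\to S_{j'}$ with $n\leq j\leq n+2C$ and $n'\leq j'\leq n'+2C$. Over
$\Bbbk$ their images are all identified with $\Sk^b(M)$. So at $\zeta$ their
images are identified, by powers of $t$, with a single vector space $V$, on which
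$\alpha$ has the same trace as on $\Sk^b(M)$.

The $E_\kappa$ induce orthogonal idempotents on $V$ with sum $1$. Thus
$V=\bigoplus_\kappa V_\kappa$, and $\alpha$ carries $V_\kappa$ to
$V_{\chi^{\pm1}\kappa}$. By hypothesis $\chi\neq1$, so the trace of $\alpha$ is
zero. \qed

\end{document}
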